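# Linear Time Vertex Enumeration of Nondegenerate Polyhedra by Amortized Pivoting

Claude

*Autonomous unpublished manuscript*

**Abstract.** Listing the vertices of a polyhedron $\{x\in\mathbb R^n : Ax=b,\ x\ge 0\}$ is a classical problem in linear programming and computational geometry. If the system is nondegenerate and has $m$ equations, a vertex has $m$ nonzero coordinates. The known pivoting algorithms, including reverse search, spend a whole tableau update of $m(n-m)$ operations on each vertex. We close this gap. Starting from one feasible tableau, our algorithm lists all vertices and unbounded edges in expected amortized $O(m)$ time each, which is linear in the size of the output. Its output is always correct, and a deterministic version is slower by a polylogarithmic factor. As a consequence, the $N$ facets of the convex hull of $n$ points in general position in $\mathbb R^d$ can be found in $O(nd^2+nN)$ expected time, compared with the $O(ndN)$ bound of Avis and Fukuda. The same bound holds for the volume of a polytope with $N$ vertices given by a nondegenerate system of $n$ inequalities.

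## 1 Introduction

A pivot of the simplex method does two jobs. It moves to an adjacent vertex, and it rewrites the tableau so that the next move can be made. For a system of $m$ equations in $n=m+d$ nonnegative variables, the first job takes $O(m)$ operations and the second takes $\Theta(md)$. When the goal is to list all vertices, only the first job produces output. It is natural to ask whether the second has to be paid for at every vertex.

Vertex enumeration by pivoting goes back at least to Balinski [4]. Its dual form is the gift-wrapping method for convex hulls [8, 20]. Dyer [10] analyzed the early methods and gave a faster one. In 1992, Avis and Fukuda [3] introduced reverse search, which lists the $N$ vertices of a nondegenerate system of $n$ inequalities in $\mathbb R^d$ in $O(ndN)$ time and $O(nd)$ space. All these methods do at least a tableau's worth of work per vertex.

Other methods are preferable when $d$ is very small compared with $n$. Seidel's shelling algorithm [19] solves $n$ linear programs and then spends $O(d^3\log n)$ time per vertex, and further bounds are known for fixed $d$ [7, 9]. Degenerate systems raise different difficulties [2, 14]. For example, a recent algorithm for 0/1-polytopes spends the time of a linear program on each vertex [13]. For nondegenerate systems with $m$ and $d$ of the same order, $O(ndN)$ has remained, to our knowledge, the best bound. It exceeds the size of the output by a factor of $d$.

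In this paper we remove this factor. For all $m$ and $d$, we list the vertices and unbounded edges of a nondegenerate system in standard form in expected amortized $O(m)$ time each. Every vertex has exactly $m$ nonzero coordinates, so this is optimal for explicit output. For inequality systems and convex hulls the bound becomes $O(n)$ per vertex or facet. This is optimal when $n=O(d)$, and for every $n$ if all slacks are to be reported. Unlike reverse search, our algorithm uses memory proportional to its output.

The algorithm computes full tableaux only at a few vertices, called centers. One column of the tableau of any vertex near a center can be obtained in $O(m)$ time. We choose the centers so that every vertex is near one, while their neighborhoods are disjoint. The cost of a tableau is then divided among the $d$ neighbors of its center. Charging an expensive iteration to many cheap ones is a known technique in enumeration, and Uno [21] gives a general form in which the charge goes to descendants in a recursion tree. Our charge goes to neighbors in the graph, since a center may have no descendants in the search tree.

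Sharing tableaux is not sufficient, because trying all $d$ columns of a vertex would again cost $\Theta(md)$. We must know in advance which columns lead to new vertices. If $m$ is much smaller than $d$, we cannot even afford to look at each column index. We therefore group the neighbors of a vertex into $m$ cliques, and recover the indices missing from these cliques without scanning them. The data structure of each clique has to be built at most twice.

Section 2 fixes the notation. Sections 3 and 4 develop the two ingredients, and Section 5 gives the algorithm and its analysis. Sections 6 and 7 treat convex hulls and volumes, and Section 8 concludes.

## 2 Preliminaries

Let $A$ be an $m\times n$ matrix of rank $m\ge1$, let $d=n-m\ge 1$, and let
$$P=\{x\in\mathbb R^n : Ax=b,\ x\ge 0\}.$$
We write $[n]=\{1,\dots,n\}$, and $B-i+j$ for $(B\setminus\{i\})\cup\{j\}$.

A *basis* is an $m$-subset $B$ of $[n]$ whose columns form a nonsingular matrix $A_B$. We store it as a sorted list. Put
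$$x^B=A_B^{-1}b,\qquad T^B=A_B^{-1}A,$$
with rows indexed by $B$. The *tableau* of $B$ consists of $x^B$ and the columns $T^B_j$ for $j\notin B$. The remaining columns are unit vectors and are not stored.

A basis $B$ is *feasible* if $x^B\ge 0$. We assume that the system is *nondegenerate*, that is, $x^B>0$ for every feasible basis. Feasible bases then correspond bijectively to the vertices of $P$, and we call them vertices. As usual for pivoting methods, the input is the tableau of one vertex $B_0$.

Two vertices are *adjacent* if they have $m-1$ common elements. The resulting graph is the graph of vertices and bounded edges of $P$, and it is connected [18]. Distances refer to this graph, and $\Gamma[B]$ denotes the set consisting of $B$ and its neighbors. The unbounded edges, or *rays*, of $P$ are the pairs $(B,j)$ such that $B$ is a vertex, $j\notin B$ and $T^B_j\le 0$.

A *solution* is a vertex or a ray, and $N$ is the number of solutions. A vertex is output as $(B,x^B)$, and a ray as $(B,j,T^B_j)$. If $P$ is bounded, $N$ is simply the number of vertices.

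The *cores* of a vertex $B$ are the $m$ sets $B-i$ with $i\in B$. Two vertices share a core if and only if they are equal or adjacent. For a core $F$, let
$$L(F)=\{j\notin F : F+j \text{ is a vertex}\}.$$

**Lemma 1.** *For every vertex $B$, the sets $L(B-i)$ for $i\in B$, together with the set $\{j : (B,j)\text{ is a ray}\}$, partition $[n]$. Given $x^B$ and $T^B_j$ for some $j\notin B$, we can in $O(m)$ time either recognize $(B,j)$ as a ray, or compute the unique neighbor $B'=B-i+j$ and the vector $x^{B'}$.*

*Proof.* An element $i\in B$ lies in $L(B-i)$ and in none of the other sets. Let $j\notin B$. The set $B-i+j$ is a basis exactly when $T^B_{ij}\neq0$. Its basic solution then has
$$x_j=\theta:=x^B_i/T^B_{ij},\qquad x_h=x^B_h-\theta\,T^B_{hj}\quad(h\in B-i).$$
Since $x^B>0$, these values are nonnegative exactly when $T^B_{ij}>0$ and $i$ minimizes $x^B_h/T^B_{hj}$ over the rows with $T^B_{hj}>0$. Such an $i$ exists unless $(B,j)$ is a ray. It is unique, since a tie would give a feasible basis with a zero basic coordinate. This ratio test and the displayed formulas take $O(m)$ time. ∎

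In particular, the numbers of neighbors and of rays at any vertex add up to $d$.

As in earlier work, an arithmetic operation or comparison on numbers takes unit time. Indices and pointers are machine words. A word is long enough to address memory proportional to the input and output, and the usual word operations, including drawing a random word, take unit time.

The algorithm does not hide work in long numbers. For integer data, it handles only quotients of minors of $(A\mid b)$, expressions of constant size in such quotients, and nonnegative integers at most $\binom{n}{m-1}$.

## 3 Sharing Tableaux

A tableau contains enough information to answer questions about nearby bases quickly. The following is the Schur complement formula, which is also used for basis updates in the simplex method [5].

**Lemma 2.** *Let $B$ and $C$ be bases with $|B\setminus C|\le 3$, and suppose that the tableau of $C$ is stored. Then any column $T^B_j$ can be computed in $O(m)$ time. After $O(m)$ preparation for the pair $B,C$, any single entry of $T^B$ can be computed in $O(1)$ time.*

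*Proof.* Put $I=C\setminus B$ and $J=B\setminus C$. Merging the two sorted lists gives $I$, $J$ and the correspondence between the rows in $B\cap C$.

The columns of $T^C$ indexed by $B$ form the nonsingular matrix $A_C^{-1}A_B$. Those indexed by $B\cap C$ are unit vectors, so the square submatrix $T^C_{I,J}$ is nonsingular. Let $u=T^C_j$ and $v=T^B_j$. Then $A_C^{-1}A_Bv=u$. Reading first the rows in $I$ and then the other rows gives
$$v_J=(T^C_{I,J})^{-1}u_I,\qquad v_h=u_h-T^C_{h,J}\,v_J\quad(h\in B\cap C).$$
Since $|I|=|J|\le3$, each entry takes constant time. ∎

Consider a graph search from $B_0$. One *iteration* takes a discovered vertex $B$, outputs its rays, and discovers and outputs its undiscovered neighbors. We call $B$ the *parent* of these neighbors. We assign to $B$ an *anchor* $a(B)$ as follows.

**Center rule.** At the start of the iteration for $B$, if some center is within distance two of $B$, let $a(B)$ be such a center. Otherwise declare $B$ a *center*, compute and store its tableau, and put $a(B)=B$.

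The first center is $B_0$, whose tableau is given. Every later center is within distance three of the anchor of its parent. Hence Lemma 2 gives its tableau in $O(md)$ time.

The number of centers is bounded by a packing argument familiar from graphs of large minimum degree; see, for example, [12].

**Lemma 3.** *If $k$ solutions have been output at the end of an iteration, there are at most $k/(d+1)$ centers at that time.*

*Proof.* Assign to a center $C$ the vertices of $\Gamma[C]$ and the rays at $C$. These are $d+1$ solutions, and all have been output by the end of the iteration for $C$. Any two centers are at distance at least three, so no solution is assigned twice. ∎

Thus we may spend $O(md)$ time at each center, at an amortized cost of $O(m)$ per solution.

## 4 Finding Undiscovered Neighbors

For every core $F$ of a discovered vertex, we keep a record with the set
$$K(F)=\{j\notin F: F+j\text{ has been discovered}\}\subseteq L(F).$$
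Each element of $K(F)$ points to the corresponding vertex, and each discovered vertex points to the records of its $m$ cores. To *register* a new vertex $B$, we find or create these records and append $i$ to $K(B-i)$ for each $i\in B$. Writing out the cores would cost $\Theta(m^2)$, so we identify them by numbers.

**Lemma 4.** *After $O(md)$ preprocessing, any fixed sequence of $k$ distinct vertices can be registered, without error, in $O(mk)$ expected time.*

*Proof.* For $F=\{f_1<\dots<f_{m-1}\}$, define
$$\operatorname{code}(F)=\sum_{\ell=1}^{m-1}\binom{f_\ell-1}{\ell}.$$
This is the number of $(m-1)$-subsets preceding $F$ in colexicographic order [16], so distinct cores have distinct codes. We tabulate $\binom{\ell-1+s}{\ell}$ for $1\le\ell<m$ and $0\le s\le d+1$ by Pascal's rule, in $O(md)$ time. For $B=\{i_1<\dots<i_m\}$ we have
$$\operatorname{code}(B-i_p)=\sum_{\ell<p}\binom{i_\ell-1}{\ell}+\sum_{\ell>p}\binom{i_\ell-1}{\ell-1}.$$
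Prefix and suffix sums therefore give all $m$ codes in $O(m)$ time.

We locate the records by universal hashing [6]. Choose independent random words $z_1,\dots,z_n$, and let $\varphi(F)$ be the exclusive or of the $z_j$ with $j\in F$. Since $\varphi(B-i)=\varphi(B)\oplus z_i$, all $m$ hash values also take $O(m)$ time.

The records, with their codes and hash values, are kept in a chained table of size $2^\ell$, addressed by the last $\ell$ bits of $\varphi$. We double the table whenever the number of records exceeds its size. Equality is tested on codes and is therefore exact. Two distinct cores collide with probability $2^{-\ell}$, so each search takes $O(1)$ expected time. All doublings together take $O(mk)$ time. ∎

By Lemma 1, the set
$$M(B)=[n]\setminus\bigcup_{i\in B}K(B-i)$$
consists exactly of the indices that give a ray at $B$ or an undiscovered neighbor of $B$. Moreover, the union is disjoint, so counts and sums over $M(B)$ can be obtained by subtraction. A single missing element is determined by such a sum, as in straggler identification [11]. We use the same two statistics to split a larger set.

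Choose a uniformly random injection $\pi:[n]\to\{0,\dots,2n-1\}$, and call $\pi(j)$ the *key* of $j$. For $K\subseteq[n]$ and an integer $0\le p\le 2n$, let
$$\sigma_K(p)=\sum_{j\in K,\ \pi(j)<p}(1,\pi(j)).$$
This pair records the number and the sum of the keys of $K$ below $p$. We prepare $\pi$, its inverse and the table of $\sigma_{[n]}$ in $O(n)$ expected time.

**Lemma 5.** *For every nonempty $K\subseteq[n]$, a* summary *of $K$ can be built in $O(|K|)$ time such that the following holds. Let $K_1,\dots,K_m$ be disjoint nonempty sets that do not depend on $\pi$, and let $M=[n]\setminus\bigcup_iK_i$. Given their summaries, $M$ can be listed without error in $O(m(|M|+1))$ expected time.*

*Proof.* Let $s=|K|$ and $\lambda=\lceil 2n/s\rceil$. Cover $\{0,\dots,2n\}$ by at most $s+1$ consecutive intervals of length $\lambda$, called buckets. For each bucket, the summary stores an unsorted list of the keys of $K$ in it, and the value of $\sigma_K$ at its left end. This takes $O(s)$ time. To evaluate $\sigma_K(p)$, we scan the bucket containing $p$.

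By disjointness, $\sigma_M(p)=\sigma_{[n]}(p)-\sum_i\sigma_{K_i}(p)$. We list $M$ by calling Missing$(0,2n)$.

> **Procedure** Missing$(p,q)$
> 1. $(c,y):=\sigma_M(q)-\sigma_M(p)$
> 2. **if** $c=0$ **then return**
> 3. **if** $c=1$ **then** report $\pi^{-1}(y)$ and **return**
> 4. $u:=\lfloor y/c\rfloor+1$
> 5. **call** Missing$(p,u)$ and Missing$(u,q)$

In step 4, the interval $[p,q)$ contains at least two distinct keys of $M$, and their mean is $y/c$. The smallest is less than $u$ and the largest is at least $u$. Thus both subintervals contain a key of $M$. It follows that each element of $M$ is reported once, and that the number of calls is $\max(1,2|M|-1)$.

For the running time, condition on the keys of the elements of $M$. This fixes all positions at which $\sigma_M$ is evaluated. The key of each $j\notin M$ is then uniform on the $2n-|M|\ge n$ unused values. Hence, for a set $K_i$ of size $s$, the expected number of its keys in a given bucket is at most
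$$\frac{s\lambda}{n}\le\frac{2n+s}{n}\le3.$$
Each evaluation of $\sigma_M$ therefore takes $O(m)$ expected time. ∎

We do not update summaries under insertions. A summary is *stale* if it has not been built or its set has changed since it was built. We rebuild a stale summary when it is next needed.

## 5 Enumeration of Vertices

It remains to find a nearby center quickly. For this purpose, a center $C$ *marks* every core of every vertex in $\Gamma[C]$ with a pointer to $C$. A new mark may overwrite an old one. The complete algorithm is as follows.

> **Algorithm** EnumVertices (tableau of $B_0$)
> 1. output and register $B_0$, and put it in a queue
> 2. **while** the queue is not empty, remove its first vertex $B$ and do steps 3–8
> 3. &emsp; **if** a core of $B$ has a mark $C$ **then** $a(B):=C$
> 4. &emsp; **else** declare $B$ a center, put $a(B):=B$, and, unless $B=B_0$, compute its tableau from the anchor of its parent
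> 5. &emsp; rebuild the stale summaries among those of $K(B-i)$, $i\in B$
> 6. &emsp; list $M(B)$, and shuffle the list uniformly with fresh random bits
> 7. &emsp; **for** each $j$ in the list, compute $T^B_j$ from the tableau of $a(B)$; **if** $(B,j)$ is a ray **then** output it, **else** output, register and enqueue the neighbor $B-i+j$, with parent $B$
> 8. &emsp; **if** $B$ is a center **then** mark all cores of all vertices in $\Gamma[B]$ with $B$

**Theorem 1.** *Given one feasible tableau of a nondegenerate system $Ax=b,\ x\ge0$ with $m$ equations, EnumVertices outputs each of the $N$ vertices and rays exactly once. It takes $O(mN)$ expected time and $O(mN)$ space. For every $k\le N$, the first $k$ solutions are output in $O(m(d+k))$ expected time.*

*Proof.* We first check that steps 3 and 4 implement the center rule. If a core of $B$ has mark $C$, then $B$ shares this core with a vertex of $\Gamma[C]$, so $B$ is within distance two of $C$. Conversely, suppose that $B$ is within distance two of an earlier center $C$. Then $B$ is equal or adjacent to a vertex of $\Gamma[C]$. They share a core, and this core has carried a mark since the iteration for $C$. Thus Lemmas 2 and 3 apply.

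By Lemma 1, the list in step 6 gives exactly the rays at $B$ and the undiscovered neighbors of $B$. Different indices give different solutions. Hence no vertex is registered twice, and all of $\Gamma[B]$ has been registered after step 7. Since the graph is connected, every vertex is output once and has one iteration. Every ray is output in the iteration of its vertex. This proves correctness for all outcomes of the random choices.

Next we justify the use of Lemmas 4 and 5, which concern fixed inputs. Call the sequence of shuffled lists the *trace* of the execution. The next vertex $B$ and the set $M(B)$ are determined by the earlier part of the trace. The shuffle makes the order of $M(B)$ uniform, whatever order Missing produced. Hence the trace has the same distribution for all values of $\pi,z_1,\dots,z_n$, and is independent of them. We condition on the trace. All registrations and all sets $K(F)$ are then fixed, while $\pi$ and the $z_j$ keep their distributions.

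Consider the end of any iteration, and let $k'$ be the number of solutions output so far. At most $k'$ vertices have been registered, and at most $k'$ iterations have been performed. The time spent so far is bounded as follows.

* *Registration and step 3.* These take $O(mk')$ expected time, by Lemma 4 and the pointers from vertices to their cores.

* *Steps 4 and 8.* A tableau takes $O(md)$ time. The set $\Gamma[B]$ is read from the $m$ core records of $B$ in $O(n)$ time, and marking takes $O(m(d+1))$ time. By Lemma 3, the total over all centers is $O(mk')$.

* *Step 5.* Fix a core $F$. Its summary is first built in the first iteration whose vertex $B$ contains $F$. Every vertex containing $F$ belongs to $\Gamma[B]$. Thus $K(F)=L(F)$ at the end of that iteration, and $K(F)$ never changes again. The summary is therefore built at most twice. Each registered vertex contributes $m$ to $\sum_F|K(F)|$, so the total is $O(mk')$.

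* *Steps 6 and 7.* By Lemmas 5, 2 and 1, these take $O(m(|M(B)|+1))$ expected time in the iteration for $B$. Every element of $M(B)$ gives a new solution, so the total is $O(mk')$.

Including preprocessing, the expected time is $O(md+mk')$. An iteration outputs at most $d$ solutions, so $k'\le k+d$ at the end of the first iteration after which $k$ solutions have been output. This proves the bound for the first $k$ solutions. Since $N\ge d+1$, the total expected time is $O(mN)$.

The vertex records, core records and summaries occupy $O(mN)$ space. By Lemma 3, so do the tableaux. ∎

Randomness is used only for bookkeeping. To remove it, we use the deterministic dictionary of Andersson and Thorup [1]. On a machine with $W$-bit words, it maintains $s$ word-sized keys in linear space, with worst-case time $O(\log\log s\cdot\log W)$ per search or insertion. Since $N=2^{O(n)}$, we may take $W=O(n)$.

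**Theorem 2.** *Under the assumptions of Theorem 1, all vertices and rays can be enumerated deterministically in $O(mN\log^3n)$ time.*

*Proof.* Omit the shuffle and put $\pi(j)=j-1$. Let the summary of $K$ be its sorted list of keys with prefix sums. It is built in $O(|K|\log n)$ time and queried in $O(\log n)$ time.

We replace the hash table by the naming technique of Karp, Miller and Rosenberg [15]. If $m=1$, there is only one core. Otherwise, fix a balanced binary tree whose leaves are the positions $1,\dots,m-1$ of a sorted core. The name of a core at a leaf is its element in that position. Each inner node has a dictionary that gives a serial number to each pair of child names it encounters, and this number is the name of the core at that node. By induction, two cores have the same name at a node exactly when they agree on the positions below it. The name at the root thus identifies the record.

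Let $B=\{i_1<\dots<i_m\}$, and consider a node with positions $\alpha,\dots,\beta$. On these positions, all cores $B-i_p$ with $p\le\alpha$ agree, and so do all those with $p\ge\beta+1$. At most $\beta-\alpha+2$ names are needed at this node. Working upwards, we name all cores of $B$ with $O(m\log n)$ dictionary operations. Each dictionary has $2^{O(n)}$ keys, so an operation takes $O(\log^2n)$ time. The rest of the analysis is unchanged. ∎

## 6 Enumeration of Facets

We first pass to inequality systems. Let $Q=\{y\in\mathbb R^d:Gy\le g\}$, where $G$ has $n>d$ rows and rank $d$. This system is nondegenerate if exactly $d$ inequalities are tight at each vertex.

**Theorem 3.** *Given a nondegenerate system of $n$ inequalities in $\mathbb R^d$ and one of its vertices, all $N$ vertices and rays can be enumerated in $O(nd^2+nN)$ expected time. Each vertex is output with its coordinates and all its slacks.*

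*Proof.* Let the $m=n-d$ rows of $A$ form a basis of the left null space of $G$. The map $y\mapsto x=g-Gy$ is an affine bijection from $Q$ onto $\{x\ge0:Ax=Ag\}$, and this system is nondegenerate. Invert the $d$ rows of $G$ that are tight at the given vertex. This expresses $y$ and the other slacks in terms of the $d$ zero slacks, and gives the initial tableau in $O(nd^2)$ time.

We keep the $d$ equations for $y$ as additional rows of every stored tableau. The variables $y_1,\dots,y_d$ are always basic, and are ignored in ratio tests and cores. The formulas in Lemmas 1 and 2 apply to these rows as well. A column now costs $O(n)$ time and a tableau costs $O(nd)$ time. The analysis of Theorem 1 gives $O(nN)$ expected time for the search. ∎

**Corollary 1.** *Suppose that $n$ points affinely span $\mathbb R^d$, and that every facet of their convex hull contains exactly $d$ of them. Then all $N$ facets, with their hyperplanes, can be enumerated in $O(nd^2+nN)$ expected time.*

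*Proof.* Translate the points $p_1,\dots,p_n$ so that their centroid is the origin. The polar $Q=\{y:p_i^{\mathsf T}y\le1\text{ for all }i\}$ is bounded. Its vertices correspond to the facets of the hull, and the tight inequalities at a vertex correspond to the points on that facet. Hence the system is nondegenerate.

To find a first vertex, start at the origin with no rows selected. Move in a nonzero direction orthogonal to the selected rows until an inequality blocks the motion, and select its row. This row is independent of the earlier ones, so $d$ steps reach a vertex. If the null space is maintained by Gaussian elimination, each step takes $O(nd)$ time. Now apply Theorem 3. ∎

## 7 Volumes

Some applications need a row of the tableau at every vertex. Lemma 2 supplies it without changing the time bound.

Let $Q=\{y:Gy\le g\}$ be bounded and nondegenerate, and let $G_v$ be the matrix of the $d$ rows tight at a vertex $v$. Suppose that $c^{\mathsf T}y$ is not constant on any edge of $Q$, and define $\gamma^v$ by $G_v^{\mathsf T}\gamma^v=c$. Lawrence [17] proved that
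$$\operatorname{vol}(Q)=\sum_v\frac{(c^{\mathsf T}v)^d}{d!\;|\det G_v|\;\prod_j\gamma^v_j}.$$

**Theorem 4.** *Given a nondegenerate system of $n$ inequalities defining a polytope in $\mathbb R^d$ with $N$ vertices, and one of these vertices, the volume can be computed in $O(nd^2+nN)$ expected arithmetic and word operations.*

*Proof.* Run the algorithm of Theorem 3 with one more row, for $c^{\mathsf T}y$. At a vertex $v$ we have
$$c^{\mathsf T}y=c^{\mathsf T}v-\sum_j\gamma^v_jx_j,$$
where $j$ ranges over the tight inequalities. Thus $\gamma^v$ is the new row of the tableau of $v$. Lemma 2 gives it from the anchor of $v$ in $O(n)$ time.

If $v$ has basis $B$, the rows of $G$ satisfy $G_i=-\sum_{j\notin B}T^B_{ij}G_j$ for $i\in B$. Passing to $B-i+j$ therefore multiplies $|\det G_v|$ by $T^B_{ij}$. So each vertex obtains its determinant from its parent in constant time, and each term of the formula costs $O(n)$ operations.

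It remains to choose $c$. Let $D$ be the least power of two with $D\ge2d\binom nd$, and draw the entries of $c$ independently and uniformly from $\{1,\dots,D\}$. This takes $O(nd)$ operations. A fixed edge is orthogonal to $c$ with probability at most $1/D$, and there are at most $d\binom nd$ edges. Hence $c$ is suitable with probability at least $1/2$. An unsuitable choice is detected by a zero entry of some $\gamma^v$, and we then restart. The expected number of trials is at most two. ∎

## 8 Conclusion

We have shown that the vertices and rays of a nondegenerate polyhedron in standard form can be listed in expected time linear in the output. Full tableaux are needed only once per $d+1$ solutions, and the edges leading to new solutions can be found without examining the others. For convex hulls and volumes, this reduces the cost per facet or vertex from $O(nd)$ to $O(n)$.

Degenerate systems can be handled by the usual perturbation. The running time then depends on the number of solutions of the perturbed system, which can be far larger than the original number [2].

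Two questions remain for nondegenerate systems. The first is whether $O(m)$ time per vertex can be combined with the polynomial space of reverse search. The second concerns inequality systems with $n$ much larger than $d$, when slacks are not requested: can the vertices be listed in $O(d)$ time each after polynomial preprocessing?

## References

1. A. Andersson, M. Thorup. Dynamic ordered sets with exponential search trees. *J. ACM* 54(3), 2007.
2. D. Avis, D. Bremner, R. Seidel. How good are convex hull algorithms? *Comput. Geom.* 7, 1997.
3. D. Avis, K. Fukuda. A pivoting algorithm for convex hulls and vertex enumeration of arrangements and polyhedra. *Discrete Comput. Geom.* 8, 1992.
4. M. L. Balinski. An algorithm for finding all vertices of convex polyhedral sets. *J. SIAM* 9, 1961.
5. J. Bisschop, A. Meeraus. Matrix augmentation and partitioning in the updating of the basis inverse. *Math. Programming* 13, 1977.
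6. J. L. Carter, M. N. Wegman. Universal classes of hash functions. *J. Comput. Syst. Sci.* 18, 1979.
7. T. M. Chan. Output-sensitive results on convex hulls, extreme points, and related problems. *Discrete Comput. Geom.* 16, 1996.
8. D. R. Chand, S. S. Kapur. An algorithm for convex polytopes. *J. ACM* 17, 1970.
9. B. Chazelle. An optimal convex hull algorithm in any fixed dimension. *Discrete Comput. Geom.* 10, 1993.
10. M. E. Dyer. The complexity of vertex enumeration methods. *Math. Oper. Res.* 8, 1983.
11. D. Eppstein, M. T. Goodrich. Straggler identification in round-trip data streams via Newton's identities and invertible Bloom filters. *IEEE Trans. Knowl. Data Eng.* 23, 2011.
12. P. Erdős, J. Pach, R. Pollack, Z. Tuza. Radius, diameter, and minimum degree. *J. Combin. Theory Ser. B* 47, 1989.
13. J. Fink, P. Hladík, A. Merino, O. Mička, T. Mütze. Faster and simpler traversal of 0/1-polytopes. arXiv:2607.17590, 2026.
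14. V. Kaibel, M. E. Pfetsch. Some algorithmic problems in polytope theory. arXiv:math/0202204, 2002.
15. R. M. Karp, R. E. Miller, A. L. Rosenberg. Rapid identification of repeated patterns in strings, trees and arrays. *STOC*, 1972.
16. D. E. Knuth. *The Art of Computer Programming*, Vol. 4A, Section 7.2.1.3. Addison-Wesley, 2011.
17. J. Lawrence. Polytope volume computation. *Math. Comp.* 57, 1991.
18. A. Schrijver. *Theory of Linear and Integer Programming*. Wiley, 1986.
19. R. Seidel. Constructing higher-dimensional convex hulls at logarithmic cost per face. *STOC*, 1986.
20. G. Swart. Finding the convex hull facet by facet. *J. Algorithms* 6, 1985.
21. T. Uno. A new approach to efficient enumeration by push-out amortization. arXiv:1407.3857, 2014.
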